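\documentclass{amsart}
\usepackage{amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\B}{\mathbb B}
\newcommand{\PP}{\mathbb P}
\newcommand{\HH}{\mathcal H}
\newcommand{\Om}{\Omega}
\newcommand{\p}{\partial}
\newcommand{\dbar}{\bar\partial}
\newcommand{\ddbar}{\partial\bar\partial}
\newcommand{\eps}{\varepsilon}
\newcommand{\norm}[1]{\left\Vert#1\right\Vert}
\newcommand{\ip}[1]{\langle#1\rangle}

\begin{document}

\title[The Donnelly--Fefferman Theorem]{The Donnelly--Fefferman Theorem on Weakly Pseudoconvex Domains: Harmonic Forms and Closed Range}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
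Donnelly and Fefferman proved that the Bergman metric of a strictly pseudoconvex domain in $\C^n$ has nonzero $L^2$ harmonic $(p,q)$-forms exactly when $p+q=n$. We prove this for every bounded pseudoconvex domain with smooth boundary. For the vanishing statement, a Lipschitz boundary is enough.

The basic estimate behind their theorem does not extend. By testing it on forms that concentrate at a boundary point, we find for each $n\geq3$ a pseudoconvex domain with real analytic boundary on which it fails. On this domain $\dbar$ does not have closed range for the Bergman metric, and that metric is not K\"ahler hyperbolic.
\end{abstract}

\maketitle

\section{Introduction}

In 1983, Donnelly and Fefferman \cite{DoFe83} determined the spaces $\HH^{p,q}(\Om)$ of $L^2$ harmonic forms for the Bergman metric $\omega=i\ddbar\log K$ of a bounded strictly pseudoconvex domain $\Om\subset\C^n$:
\begin{equation}\label{eq:DF}
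\dim\HH^{p,q}(\Om)=\begin{cases}0,&p+q\neq n,\\ \infty,&p+q=n.\end{cases}
\end{equation}
On such domains the vanishing is explained by the basic estimate
\begin{equation}\label{eq:basic}
\norm{f}_\omega^2\leq C\big(\norm{\dbar f}_\omega^2+\norm{\dbar^*f}_\omega^2\big),
\end{equation}
which holds for $(p,q)$-forms with $p+q\neq n$ and also gives closed range for $\dbar$. It has remained open whether \eqref{eq:DF} and \eqref{eq:basic} hold on weakly pseudoconvex domains, even on those of finite type.

The earlier work rests on controlling a primitive of $\omega$. Gromov \cite{Gro91} proved \eqref{eq:basic} for $p+q\ne n$ on any complete K\"ahler manifold whose K\"ahler form has a bounded primitive; such metrics are called K\"ahler hyperbolic. Donnelly \cite{Don94,Don97} showed that $\p\log K$ is bounded on several classes of domains, among them finite type domains in $\C^2$ and convex domains of finite type. He also gave an example where it is unbounded. Harmonic forms still vanish if a primitive grows at most linearly, by Cao and Xavier \cite{CaXa01} and Jost and Zuo \cite{JoZu00}, or if $|\p\log K|^2_\omega\leq A+B\log K$, by McNeal \cite{McN02}. In the middle degree, Ohsawa \cite{Ohs89} obtained infinite dimensional $L^2$ cohomology from one nondegenerate boundary point. We know of no earlier proof of \eqref{eq:DF} for general finite type domains, and of no earlier smooth pseudoconvex domain on which \eqref{eq:basic} fails off the middle degree.

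In this paper we answer both questions: \eqref{eq:DF} always holds, and \eqref{eq:basic} can fail. Our starting point is the method by which Harrington and Raich \cite{HaRa19}, building on H\"ormander \cite{Hor65}, found necessary conditions for strong closed range estimates. They test an estimate on forms that concentrate at a boundary point, along a dilation coupled to the parameter $t$ of a family of weights. The estimate passes to a model, where it can be decided. We do the same with \eqref{eq:basic}. Our family of weights comes from the Fourier expansion of the Bergman kernel. Since the Levi form is degenerate, there is a choice of dilation, and we tune it so that the model has compact fibers. Such a model carries harmonic forms off the middle degree.

A proof of \eqref{eq:DF} must therefore avoid \eqref{eq:basic}. Ours uses no bound on $\p\log K$. We show that the extremal functions for the Bergman metric at $z$ concentrate at nearly the same distance from the boundary as $z$. This produces cutoff functions with small complex Hessian, which allow both derivatives to be moved off $\log K$.

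The main results are stated next. Section \ref{sec:notation} contains notation and the quoted results. Vanishing is proved in Section \ref{sec:suff}, and the estimate is disproved in Section \ref{sec:nec}. Section \ref{sec:apps} treats the middle degree and closed range.

\subsection{Statements of the Main Results}

\begin{thm}\label{thm:vanish}
Let $\Om\subset\C^n$ be a bounded pseudoconvex domain with Lipschitz boundary. Then $\HH^{p,q}(\Om)=\{0\}$ whenever $p+q\neq n$.
\end{thm}

With a smooth boundary we obtain the full statement of Donnelly and Fefferman.

\begin{thm}\label{thm:full}
Formula \eqref{eq:DF} holds on every bounded pseudoconvex domain in $\C^n$ with $C^\infty$ boundary.
\end{thm}

The estimate behaves differently.

\begin{thm}\label{thm:fail}
For $n\geq3$, let
\[
\Om_n=\big\{(z_1,z_2,w)\in\C^2\times\C^{n-2}:\ |w|^2+|z_1|^{106}+|z_2|^{106}+|z_1^8z_2^5|^2<1\big\}.
\]
This is a bounded pseudoconvex domain with real analytic boundary, and hence of finite type. The basic estimate \eqref{eq:basic} fails on $\Om_n$ for $(n-2,0)$-forms.
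\end{thm}

\begin{cor}\label{cor:range}
For the Bergman metric of $\Om_n$, the range of $\dbar:L^2_{n-2,0}\to L^2_{n-2,1}$ is not closed. The $L^2$ Dolbeault cohomology in bidegree $(n-2,1)$ is infinite dimensional, although there are no nonzero harmonic forms of that bidegree. The Bergman metric of $\Om_n$ is not quasi-isometric to any K\"ahler hyperbolic metric.
\end{cor}

\begin{rem}
By \cite{Don97}, three is the smallest dimension in which a finite type example can exist. We do not decide whether \eqref{eq:basic} can fail on a smooth domain of infinite type in $\C^2$. The domain $\Om_3$ is of the kind that Herbort \cite{Her83} introduced to exhibit irregular growth of the Bergman kernel. The exponents are chosen to keep the arithmetic simple.
\end{rem}

\section{Notation}\label{sec:notation}

\subsection{$L^2$ spaces}
Throughout, $\Om\subset\C^n$ is a bounded pseudoconvex domain with Lipschitz boundary, and $\delta$ is the distance to $\p\Om$. For functions, $\ip{\cdot,\cdot}$ and $\norm{\cdot}$ refer to Lebesgue measure. We write $A^2$ for the Bergman space, $\Pi$ for the orthogonal projection onto it, $K(\zeta,z)$ for the Bergman kernel, and $K(z)=K(z,z)$. Norms with a subscript $\omega$, and the spaces $L^2_{p,q}$, are taken in the Bergman metric and its volume form $dV_\omega$. This metric is complete \cite{BlPf98,Her99}.

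\subsection{Harmonic forms}
Set $\HH^{p,q}=L^2_{p,q}\cap\ker\dbar\cap\ker\dbar^*$. We use the following standard facts about complete K\"ahler manifolds.
\begin{itemize}
\item Forms in $\HH^{p,q}$ are smooth and closed.
\item Conjugation, the Hodge star, and multiplication by $\omega$ preserve $L^2$ harmonic forms.
\item Smooth compactly supported forms are dense in the graph norm of $\dbar$, and in the joint graph norm of $\dbar$ and $\dbar^*$. In particular, $\ker\dbar=\HH^{p,q}\oplus\overline{\dbar C_0^\infty}$.
\end{itemize}

\begin{defn}
The \emph{basic estimate holds in bidegree $(p,q)$} if there is a constant $C$ such that \eqref{eq:basic} is true for all smooth compactly supported $(p,q)$-forms $f$.
\end{defn}

\subsection{Weights and weighted estimates}
By Diederich and Forn\ae ss \cite{DiFo77} for $C^2$ boundaries, and Harrington \cite{Har08} for Lipschitz boundaries, there are $\eta>0$ and a strictly plurisubharmonic function $\varrho$ on $\Om$ with $C^{-1}\delta^\eta\leq-\varrho\leq C\delta^\eta$. After Richberg regularization we may assume that $\varrho$ is smooth. Set $\psi=-\log(-\varrho)$. Then
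\[
\psi=\eta\log(1/\delta)+O(1),\qquad i\p\psi\wedge\dbar\psi\leq i\ddbar\psi .
\]
Since $\operatorname{Vol}(\Om)^{-1}\leq K\leq C\delta^{-2n}$, we have
\begin{equation}\label{eq:logK}
|\log K|\leq C\psi\quad\text{where }\psi\geq1.
\end{equation}

We quote three results. The first is H\"ormander's estimate \cite{Hor65}, in the version for nonsmooth weights given in \cite{Blo05}.
\begin{enumerate}
\item[(A)] Let $\Phi$ be plurisubharmonic on $\Om$. Let $f$ be a $\dbar$-closed $(0,1)$-form with $L^2_{\rm loc}$ coefficients and $i\bar f\wedge f\leq H\,i\ddbar\Phi$, where $H\geq0$ is locally bounded. Then $\dbar u=f$ has a solution with $\int|u|^2e^{-\Phi}\leq\int He^{-\Phi}$.
\end{enumerate}
Berndtsson and Charpentier \cite{BeCh00} proved that $\Pi$ is bounded on $L^2(\Om,e^{\phi})$ if $i\p\phi\wedge\dbar\phi\leq c\,i\ddbar\phi$ for some $0<c<1$. Taking $\phi=\psi/2$ and using that $\Pi$ is self-adjoint, we get the second result.
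\begin{enumerate}
\item[(B)] For $a=\pm\frac12$ and compactly supported $f\in L^2(\Om)$,
\[
\int|\Pi f|^2e^{-a\psi}\leq C\int|f|^2e^{-a\psi}.
\]
\end{enumerate}
Let $g_z<0$ be the pluricomplex Green function with pole $z$, and let $S_z=\{g_z\leq-1\}$. B\l ocki \cite[Theorem 5.2]{Blo05} showed that when a function such as $\varrho$ exists and $\delta(z)$ is small,
\[
C^{-1}\delta(z)|\log\delta(z)|^{-C}\leq\delta\leq C\delta(z)|\log\delta(z)|^{C}\quad\text{on }S_z;
\]
see also \cite{Che17}. In terms of $\psi$, this is the third result.
\begin{enumerate}
\item[(C)] If $\psi(z)$ is large, then $|\psi-\psi(z)|\leq C\log\psi(z)$ on $S_z$.
\end{enumerate}

Finally, fix a smooth function $\kappa:\mathbb R\to[0,1]$ with $\kappa=0$ on $(-\infty,\frac14]$ and $\kappa=1$ on $[\frac34,\infty)$.

\section{Sufficient Conditions for the Vanishing of Harmonic Forms}\label{sec:suff}

Let $J_z=\{h\in A^2:h(z)=0,\ dh(z)=0\}$. The first step in the next proof is the localization argument of \cite{Her99,Blo05}. Its combination with (B) is close to the estimates for the Bergman kernel in \cite{Che17}.

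\begin{lem}\label{lem:conc}
If $\psi(z)$ is large and $e\in A^2$ is a unit vector orthogonal to $J_z$, then
\[
\norm{(\psi-\psi(z))e}\leq C\log\psi(z).
\]
The constant is independent of $z$ and $e$.
\end{lem}

\begin{proof}
We first show that
\begin{equation}\label{eq:local}
|\ip{h,e}|^2\leq C\int_{S_z}|h|^2\qquad\text{for all }h\in A^2.
\end{equation}
Write $g=g_z$ and $\chi=\kappa(-1-g)$. Then $\chi=1$ where $g\leq-2$, and $\chi=0$ where $g\geq-1$. The function $\Phi=2(n+1)g+e^g$ is plurisubharmonic, and $i\ddbar\Phi\geq e^gi\p g\wedge\dbar g$ away from $z$. So (A) applies to $f=\dbar(\chi h)$, with $H=C|h|^2$ on $\{-2\leq g\leq-1\}$ and $H=0$ elsewhere. We obtain $u$ with
\[
\dbar u=\dbar(\chi h),\qquad \int|u|^2e^{-\Phi}\leq C\int_{S_z}|h|^2 .
\]
Near $z$, the function $u$ is holomorphic and $e^{-\Phi}\geq c|\zeta-z|^{-2(n+1)}$. Hence $u$ vanishes to second order at $z$. Thus $h'=\chi h-u$ is holomorphic and $h-h'\in J_z$. Since $e^{-\Phi}\geq e^{-1}$, we also have $\norm{h'}^2\leq C\int_{S_z}|h|^2$. Now \eqref{eq:local} follows from $\ip{h,e}=\ip{h',e}$.

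Let $a=\pm\frac12$, and let $f\in L^2(\Om)$ have compact support. By \eqref{eq:local} and (B),
\[
|\ip{f,e}|^2=|\ip{\Pi f,e}|^2\leq C\int_{S_z}|\Pi f|^2\leq C\Big(\sup_{S_z}e^{a\psi}\Big)\int|f|^2e^{-a\psi}.
\]
By duality, $\int|e|^2\exp(a\psi)\leq C\sup_{S_z}\exp(a\psi)$. Put $\Psi=|\psi-\psi(z)|$. Using both signs of $a$ and (C), we find
\[
\int|e|^2\exp(\Psi/2)\leq\exp(M/2),\qquad M=C\log\psi(z).
\]
Since $(\Psi-M)_+^2\leq8\exp((\Psi-M)/2)$, we conclude that $\norm{\Psi e}\leq M+\sqrt8$.
\end{proof}

Our cutoff functions are built from Berezin transforms. Coburn \cite{Cob05} and Engli\v s and Zhang \cite{EnZh06} bounded the derivatives of a Berezin transform in the Bergman metric. Lemma \ref{lem:conc} will show that these derivatives are small when the symbol varies slowly with $\psi$.

\begin{lem}\label{lem:cutoff}
For every large $R$ there is $\chi_R\in C_0^\infty(\Om)$ such that $0\leq\chi_R\leq1$, $\chi_R=1$ on $\{\psi\leq R\}$, $\chi_R=0$ on $\{\psi\geq2R\}$, and
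\[
|\ddbar\chi_R|_\omega\leq C\,\frac{\log R}{R}.
\]
\end{lem}

\begin{proof}
Let $f=\min\{1,\max\{0,2-\psi/R\}\}$, and define the smooth function
\[
\tilde f(z)=\frac1{K(z)}\int_\Om f(\zeta)|K(\zeta,z)|^2\,dV(\zeta).
\]
Fix $z$ in $W=\{R/2<\psi<4R\}$, and $X\in\C^n$ with $\sum(\log K)_{j\bar k}(z)X_j\bar X_k=1$. The map $v(t)=K(\cdot,z+\bar tX)$ is holomorphic near $t=0$, with values in $A^2$. Set
\[
e_0=\frac{v(0)}{\norm{v(0)}},\qquad \hat v(t)=\frac{v(t)}{\ip{v(t),e_0}}=e_0+te_1+O(t^2).
\]
Since $\hat v(t)-e_0\perp e_0$, we have $\norm{\hat v(t)}^2=1+|t|^2\norm{e_1}^2+O(|t|^3)$. Since $\norm{v(t)}^2=K(z+\bar tX)$, applying $\p_t\p_{\bar t}\log$ at $t=0$ gives $\norm{e_1}=1$. The vectors $e_0$ and $e_1$ are linear combinations of $v(0)$ and $v'(0)$. These represent the functionals $h\mapsto h(z)$ and $h\mapsto Xh(z)$, so $e_0$ and $e_1$ are orthogonal to $J_z$.

Let $f_0=f-f(z)$. Then $|f_0|\leq|\psi-\psi(z)|/R$, and Lemma \ref{lem:conc} gives
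\[
\norm{f_0e_0}+\norm{f_0e_1}\leq C\,\frac{\log R}{R}.
\]
Now
\[
\tilde f(z+\bar tX)-f(z)=\frac{\ip{f_0\hat v(t),\hat v(t)}}{\norm{\hat v(t)}^2}.
\]
At $t=0$, this function and its derivatives $\p_t$ and $\p_t\p_{\bar t}$ equal, respectively,
\[
\ip{f_0e_0,e_0},\qquad \ip{f_0e_1,e_0},\qquad \ip{f_0e_1,e_1}-\ip{f_0e_0,e_0}.
\]
Since $\tilde f$ is real and $X$ is an arbitrary unit vector, it follows that
\begin{equation}\label{eq:berezin}
|\tilde f-f|+|d\tilde f|_\omega+|\ddbar\tilde f|_\omega\leq C\,\frac{\log R}{R}\quad\text{on }W.
\end{equation}
For large $R$, the function $\kappa(\tilde f)$ therefore equals $1$ on $W\cap\{\psi\leq R\}$ and $0$ on $W\cap\{\psi\geq2R\}$. Extend it from $W$ by these constants to obtain $\chi_R$. The support is compact because $\psi$ is an exhaustion. The bound on $\ddbar\chi_R$ follows from \eqref{eq:berezin} and the chain rule.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:vanish}]
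By the Hodge star, it suffices to treat $p+q<n$. Let $\alpha\in\HH^{p,q}$. Then $\omega\wedge\alpha$ is harmonic, so both $\alpha$ and $*\overline{\omega\wedge\alpha}$ are closed. Hence
\[
T=\alpha\wedge*\overline{\omega\wedge\alpha}
\]
is a closed form of type $(n-1,n-1)$. In particular, $\p T=\dbar T=0$. Moreover,
\[
|T|_\omega\leq C|\alpha|_\omega^2,\qquad \omega\wedge T=|\omega\wedge\alpha|_\omega^2\,dV_\omega.
\]
We integrate by parts twice, and then apply \eqref{eq:logK} and Lemma \ref{lem:cutoff}:
\begin{align*}
\int_{\{\psi\leq R\}}|\omega\wedge\alpha|_\omega^2\,dV_\omega
&\leq\int_\Om\chi_R\,i\ddbar\log K\wedge T
=\int_\Om(\log K)\,i\ddbar\chi_R\wedge T\\
&\leq C\log R\int_{\{R\leq\psi\leq2R\}}|\alpha|_\omega^2\,dV_\omega .
\end{align*}
Take $R=2^j$, and let $a_j$ denote the last integral. Then $\sum a_j\leq2\norm{\alpha}_\omega^2<\infty$. Since $\sum1/j$ diverges, $\liminf ja_j=0$. The left side increases to $\norm{\omega\wedge\alpha}_\omega^2$, so $\omega\wedge\alpha=0$. Multiplication by $\omega$ is injective on forms of degree less than $n$, and therefore $\alpha=0$.
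\end{proof}

\section{Necessary Conditions for the Basic Estimate}\label{sec:nec}

We first isolate the testing argument. The model may include a divisor that the rescalings never reach, and this is what permits compact fibers.

\begin{defn}
A complete K\"ahler manifold $(Y,\omega_\infty)$ of dimension $n$ is a \emph{model} for $\Om$ if there is a normal crossing divisor $Z\subset Y$ with the following property. For each open set $U\Subset Y\setminus Z$ there are injective holomorphic maps $\Phi_j:U\to\Om$ such that $\Phi_j^*\omega\to\omega_\infty$ in $C^1(U)$.
\end{defn}

\begin{prop}\label{prop:nec}
If the basic estimate holds on $\Om$ in bidegree $(p,q)$, then no model for $\Om$ carries a nonzero $L^2$ harmonic $(p,q)$-form.
\end{prop}

\begin{proof}
Let $f$ be a smooth $(p,q)$-form with compact support in $Y\setminus Z$. Apply \eqref{eq:basic} to $(\Phi_j^{-1})^*f$, extended by zero, and let $j\to\infty$. This gives \eqref{eq:basic} for $f$ in the metric $\omega_\infty$, with the same constant.

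Next let $f$ have compact support in $Y$. Let $s$ be the canonical section of $\mathcal O(Z)$, with its length measured in a smooth metric, and set $\chi_\eps=\kappa(1+\eps\log|s|)$. This function vanishes where $|s|\leq e^{-3/(4\eps)}$, and tends to $1$ off $Z$ as $\eps\to0$. In local coordinates with $Z=\{x_1\cdots x_k=0\}$,
\[
|d\chi_\eps|^2\leq C\eps^2\Big(1+\sum_{i\leq k}|x_i|^{-2}\Big),
\]
and $|x_i|\geq ce^{-1/\eps}$ on the support of $\chi_\eps$. So $\int|d\chi_\eps|^2=O(\eps)$ over the support of $f$. Hence $\chi_\eps f\to f$ in the graph norm of $\dbar$ and $\dbar^*$, and \eqref{eq:basic} holds for $f$.

By completeness, \eqref{eq:basic} extends to all $L^2$ forms in the domains of $\dbar$ and $\dbar^*$. It forces the harmonic ones to vanish.
\end{proof}

We now turn to $\Om_n$. Put $m=n-2$, and let $\B\subset\C^m$ be the unit ball. With $s_i=|z_i|^2$, we have $\Om_n=\{|w|^2+P<1\}$, where
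\[
P=s_1^8s_2^5+s_1^{53}+s_2^{53}.
\]
For a pair $b=(b_1,b_2)$ of positive integers, write $|b|=b_1+b_2$ and
\[
\mu(b)=\min\{b_1+9b_2,\ 6b_1+b_2\},\qquad \nu_b=m+1+\frac{\mu(b)}{53}.
\]
Thus $\mu(b)$ is the minimum of $b\cdot x$ over $x=(1,9)$ and $x=(6,1)$. These are the vertices of the region $\{8x_1+5x_2\geq53,\ x_1\geq1,\ x_2\geq1\}$. We will dilate according to the interior point $(4,5)$, which leads to the function
\[
F(b)=4b_1+5b_2-\mu(b)=\max\{3b_1-4b_2,\ 4b_2-2b_1\}.
\]
Adding the two entries gives $b_1\leq2F(b)$, and then $4b_2\leq5F(b)$. So $F(b)\geq|b|/4$, and $F(b)\leq2$ forces $b_2\leq2$. Checking $b_2=1$ and $b_2=2$, we find
\begin{equation}\label{eq:F}
F=2\ \text{ on }\ \mathcal B=\{(1,1),(2,1),(3,2)\},\qquad F\geq3\ \text{ elsewhere}.
\end{equation}

\begin{lem}\label{lem:kernel}
On the diagonal, the Bergman kernel of $\Om_n$ has the form
\[
K=\sum_b|z_1^{b_1-1}z_2^{b_2-1}|^2\,k_b(w).
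\]
With $r=1-|w|^2$, the coefficients satisfy:
\begin{enumerate}
\item $r^{\nu_b}k_b(w)\leq C\,8^{|b|}$ for all $b$ and all $w\in\B$;
\item for $b\in\mathcal B$, $r^{\nu_b}k_b(w)$ tends to a constant $c_b>0$ as $r\to0$.
\end{enumerate}
\end{lem}

\begin{proof}
The monomials form an orthogonal basis of $A^2$. This gives the expansion, with
\[
k_b(w)=\sup\big\{|h(w)|^2:\ h\in\mathcal O(\B),\ \Vert z_1^{b_1-1}z_2^{b_2-1}h\Vert_{L^2(\Om_n)}\leq1\big\}.
\]
For (1), let $x$ be a vertex with $b\cdot x=\mu(b)$. On the bidisc $\Delta=\{s_i<\frac14r^{x_i/53},\ i=1,2\}$ we have $P<r/2$. So $\Om_n$ contains the product of $\Delta$ with the ball of radius $(1-r/2)^{1/2}$. The Bergman kernel of that ball at $w$ is at most $Cr^{-m-1}$, and
\[
\int_\Delta|z_1^{b_1-1}z_2^{b_2-1}|^2\,dV=\frac{\pi^2\,r^{\mu(b)/53}}{4^{|b|}\,b_1b_2}.
\]
Since $b_1b_2\leq2^{|b|}$, this proves (1).

For (2), computing the norms of the monomials gives
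\[
k_b(w)=\frac1{\pi^n}\sum_{j\geq0}\frac{(j+m)!}{j!}\,\frac{|w|^{2j}}{I_b(j+m)},
\]
where
\[
I_b(t)=\int_0^\infty\!\!\int_0^\infty s_1^{b_1-1}s_2^{b_2-1}(1-P)_+^t\,ds_1\,ds_2 .
\]
If $b=(1,1)$ or $b=(3,2)$, then $\mu(b)=6b_1+b_2$. Substitute $s_1=t^{-6/53}\sigma_1$ and $s_2=t^{-1/53}\sigma_2$, so that
\[
tP=\sigma_1^8\sigma_2^5+\sigma_2^{53}+t^{-5}\sigma_1^{53}.
\]
Since $(1-P)_+^t\leq e^{-tP}$, dominated convergence yields
\[
t^{\mu(b)/53}I_b(t)\longrightarrow\iint\sigma_1^{b_1-1}\sigma_2^{b_2-1}e^{-\sigma_1^8\sigma_2^5-\sigma_2^{53}}\,d\sigma_1\,d\sigma_2 .
\]
Integrating first in $\sigma_1$ shows that this integral is finite, because $8b_2>5b_1$.

If $b=(2,1)$, then $\mu(b)=b_1+9b_2$, and we substitute $s_1=t^{-1/53}\sigma_1$ and $s_2=t^{-9/53}\sigma_2$. The limiting exponential is now $e^{-\sigma_1^8\sigma_2^5-\sigma_1^{53}}$, and the integral is finite because $5b_1>8b_2$.

In each case, the coefficient of $|w|^{2j}$ in $k_b$ is asymptotic to a positive multiple of $j^{\nu_b-1}$. Comparison with the binomial series for $(1-|w|^2)^{-\nu_b}$ proves (2).
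\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:fail}]
The polynomial $|w|^2+P-1$ is plurisubharmonic, and its radial derivative is positive on its zero set. So $\Om_n$ is a bounded pseudoconvex domain with real analytic boundary. Such domains have finite type \cite{DiFo78}.

\textbf{Step 1:} We rescale the metric. For $0<a<1$ and $v=(v_1,v')\in\B$, set
\[
h_a(v)=\frac{\sqrt{1-a^2}}{1+av_1},\qquad \phi_a(v)=\Big(\frac{v_1+a}{1+av_1},\ h_a(v)v'\Big).
\]
Then $\phi_a$ is an automorphism of $\B$, and $1-|\phi_a(v)|^2=|h_a(v)|^2(1-|v|^2)$. Since $\operatorname{Re}h_a>0$, its powers are well defined. On $(\C^*)^2\times\B$, define the injective holomorphic map
\[
\Phi_a(y,v)=(z_1,z_2,w)=\big(h_a^{4/53}y_1,\ h_a^{5/53}y_2,\ \phi_a(v)\big).
\]
Let $\eps=|h_a|^{2/53}$. As $a\to1$, we have $\eps\to0$ uniformly on compact sets. On such a set, $r=\eps^{53}(1-|v|^2)$ and $P=O(\eps^{57})$. So $\Phi_a$ maps any given compact set into $\Om_n$ once $a$ is close to $1$.

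Define
\[
G_a=|z_1z_2|^2\,|h_a|^{2(m+1)}\,\eps^{-2}\,K\circ\Phi_a .
\]
The factor multiplying $K\circ\Phi_a$ is the squared modulus of a nonvanishing holomorphic function. Hence $\Phi_a^*\omega=i\ddbar\log G_a$. Writing $y^b=y_1^{b_1}y_2^{b_2}$, we have
\[
G_a=\sum_b\eps^{F(b)-2}\,\frac{|y^b|^2}{(1-|v|^2)^{\nu_b}}\;r^{\nu_b}k_b(w).
\]
If $b\notin\mathcal B$, then $F(b)-2\geq F(b)/3\geq|b|/12$ by \eqref{eq:F}. By Lemma \ref{lem:kernel}(1), on a compact set these terms contribute at most $\sum_b(C\eps^{1/12})^{|b|}$, which tends to zero. By Lemma \ref{lem:kernel}(2),
\[
G_a\longrightarrow G=\sum_{b\in\mathcal B}\frac{c_b|y^b|^2}{(1-|v|^2)^{\nu_b}}
\]
locally uniformly.

Each $G_a$ is a sum of squared moduli of holomorphic functions. By the Cauchy--Schwarz inequality, the polarizations of the $G_a$ are locally uniformly bounded. They are holomorphic in one argument and antiholomorphic in the other, so Cauchy's estimates bound all derivatives of $G_a$ locally. The convergence therefore holds in $C^\infty_{\rm loc}$. Since $G>0$, we conclude that $\Phi_a^*\omega\to i\ddbar\log G$ in $C^\infty_{\rm loc}$.

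\textbf{Step 2:} We identify the model. The map
\[
y\longmapsto[y^b]_{b\in\mathcal B}=[1:y_1:y_1^2y_2]
\]
is a biholomorphism from $(\C^*)^2$ onto the complement of the coordinate lines in $\PP^2$. Let $[u_b]_{b\in\mathcal B}$ be homogeneous coordinates. Put $\lambda=-\log(1-|v|^2)$ and $\nu=\min_{\mathcal B}\nu_b>0$. Then $i\ddbar\log G$ extends to $Y=\PP^2\times\B$ as the smooth closed form
\[
\omega_\infty=\nu\,i\ddbar\lambda+i\ddbar\log\sum_{b\in\mathcal B}c_b|u_b|^2e^{(\nu_b-\nu)\lambda}.
\]
The second term is semipositive, because the logarithm of a sum of exponentials of plurisubharmonic functions is plurisubharmonic. It restricts to a Fubini--Study form on each fiber $\PP^2\times\{v\}$. The first term is the pullback of a complete K\"ahler metric on $\B$. So $\omega_\infty$ is positive definite, and it is complete because the fibers are compact. Thus $(Y,\omega_\infty)$ is a model for $\Om_n$, with $Z=\{\prod_bu_b=0\}$.

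\textbf{Step 3:} We find a harmonic form on the model. The $(m,0)$-form $\alpha=dv_1\wedge\dots\wedge dv_m$ is holomorphic on $Y$, and $\dbar^*\alpha=0$ for reasons of type. Its squared norm is a constant multiple of
\[
\int_Yi^{m^2}\alpha\wedge\bar\alpha\wedge\omega_\infty^2=(2\pi)^2\int_\B i^{m^2}\alpha\wedge\bar\alpha<\infty .
\]
So $\alpha$ is a nonzero $L^2$ harmonic form. By Proposition \ref{prop:nec}, the basic estimate fails on $\Om_n$ in bidegree $(m,0)=(n-2,0)$.
\end{proof}

\section{Applications}\label{sec:apps}

\subsection{The Middle Degree}
Since $\dbar$ need not have closed range, infinite dimensional $L^2$ cohomology does not by itself produce harmonic forms. We construct them from test forms supported near one boundary point. The correction term $\sigma$ below is modeled on Rumin's construction for contact manifolds \cite{Rum94}.

\begin{proof}[Proof of Theorem \ref{thm:full}]
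By Theorem \ref{thm:vanish}, only the case $p+q=n$ remains. The space $\HH^{n,0}$ is $A^2\,dz_1\wedge\dots\wedge dz_n$, and $\HH^{0,n}$ is its conjugate. So assume $p,q\geq1$.

Let $\rho$ be a smooth defining function. A boundary point farthest from the origin is strictly pseudoconvex. On a small neighborhood $U$ of it, choose a smooth frame of $(1,0)$-forms $\theta_1,\dots,\theta_n$ with $\theta_n=\p\rho$. Call a form \emph{tangential} if it involves neither $\theta_n$ nor $\bar\theta_n$, and let $\tau$ take a form to its tangential part. By the Gram--Schmidt process we may assume that
\[
\ell:=\tau(\ddbar\rho)=\sum_{j<n}\theta_j\wedge\bar\theta_j .
\]
By Diederich's estimate \cite{Die70} and localization of the Bergman metric \cite{DFH84}, after shrinking $U$ we have
\[
\omega\approx\delta^{-1}\sum_{j<n}i\theta_j\wedge\bar\theta_j+\delta^{-2}\,i\theta_n\wedge\bar\theta_n\quad\text{on }U\cap\Om.
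\]
Thus $dV_\omega\approx\delta^{-n-1}dV$ there. A bounded form of degree $n$ with no tangential part has squared pointwise norm $O(\delta^{n+1})$. If it is supported in $U$, it is therefore in $L^2$.

Let $\gamma$ be a smooth tangential $(p,q-1)$-form with compact support in $U$. By the Lefschetz isomorphism in dimension $n-1$, multiplication by $\ell$ maps tangential $(p-1,q-1)$-forms bijectively onto tangential $(p,q)$-forms. Set
\[
\sigma=\ell^{-1}\tau(\dbar\gamma),\qquad \hat\gamma=\gamma+\theta_n\wedge\sigma,\qquad \alpha=\dbar\hat\gamma .
\]
Then $\alpha=\dbar\gamma-\ddbar\rho\wedge\sigma-\theta_n\wedge\dbar\sigma$ has no tangential part. So $\alpha$ is a $\dbar$-closed element of $L^2_{p,q}$. Modulo $\bar\theta_n$ we can write $\alpha\equiv\theta_n\wedge D\gamma$, where $D\gamma$ is a tangential $(p-1,q)$-form. The operator $D$ has order two, with principal part $-\tau\dbar\,\ell^{-1}\tau\dbar$.

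We claim that, for each $x\in U\cap\p\Om$, there is such a $\gamma$ supported in any given neighborhood of $x$ with $D\gamma(x)\neq0$. Choose a smooth function $b$ supported in that neighborhood, with $b(x)=0$ and $db(x)=\bar\theta_1$. Let
\[
\beta=\theta_2\wedge\dots\wedge\theta_p\wedge\bar\theta_{p+1}\wedge\dots\wedge\bar\theta_{n-1},\qquad \gamma=b^2\,\theta_1\wedge\beta .
\]
Only the principal part of $D$ contributes at $x$. Since $\bar\theta_1\wedge\theta_1\wedge\beta=-\ell\wedge\beta$, we get $D\gamma(x)=2\bar\theta_1\wedge\beta\neq0$, as claimed.

Apply the same construction to a tangential $(q,p-1)$-form $\gamma'$, to obtain a $\dbar$-closed form $\alpha'=\dbar\hat\gamma'\in L^2_{q,p}$. An $(n,n-1)$-form containing $\bar\theta_n$ restricts to zero on $\p\Om$. Stokes' theorem therefore gives
\[
\int_\Om\alpha'\wedge\alpha=\int_{\p\Om}\hat\gamma'\wedge\alpha=\int_{\p\Om}\gamma'\wedge\theta_n\wedge D\gamma .
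\]
The wedge pairing between tangential $(q,p-1)$-forms and tangential $(p-1,q)$-forms is nondegenerate. So the last integral is nonzero for some $\gamma'$ supported in the same neighborhood of $x$.

Using infinitely many disjoint neighborhoods, we obtain $\dbar$-closed forms $\alpha_j\in L^2_{p,q}$ and $\alpha_j'\in L^2_{q,p}$ with $\int\alpha_i'\wedge\alpha_j=\delta_{ij}$. The functionals $\int\alpha_i'\wedge\,\cdot\,$ are continuous on $L^2_{p,q}$ and vanish on $\overline{\dbar C_0^\infty}$. Hence the harmonic projections of the $\alpha_j$ are linearly independent, and $\dim\HH^{p,q}=\infty$.
\end{proof}

\subsection{Closed Range and K\"ahler Hyperbolicity}

\begin{proof}[Proof of Corollary \ref{cor:range}]
On $(n-2,0)$-forms we have $\dbar^*=0$. So the kernel of $\dbar$ in $L^2_{n-2,0}$ is $\HH^{n-2,0}$, which is trivial by Theorem \ref{thm:vanish}. If the range were closed, the closed graph theorem would give
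\begin{equation}\label{eq:p0}
\norm{f}_\omega\leq C\norm{\dbar f}_\omega
\end{equation}
for all $(n-2,0)$-forms $f$ in the domain of $\dbar$. This contradicts Theorem \ref{thm:fail}.

If the range of a closed operator has finite codimension in a closed subspace, then it is closed. So the range of $\dbar$ has infinite codimension in $\ker\dbar\subset L^2_{n-2,1}$. On the other hand, $\HH^{n-2,1}=\{0\}$ by Theorem \ref{thm:vanish}.

Finally, \eqref{eq:p0} involves no derivatives of the metric, so it is invariant under quasi-isometry. It holds for every complete K\"ahler metric with a bounded primitive, by Gromov's theorem \cite{Gro91}. Hence no such metric on $\Om_n$ is quasi-isometric to the Bergman metric.
\end{proof}

\end{document}
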